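\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\title[Eisenstein series on limit categories]{Eisenstein series and Hecke operators on limit categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\LL}{\mathbf{L}}
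\newcommand{\tL}{\widetilde{\mathbf{L}}}
\newcommand{\IL}{\operatorname{Ind}\mathbf{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\otimes^{\Omega!}}
\newcommand{\Hig}{\mathrm{Higgs}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\wmax}{\mathrm{wt}^{\max}}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\IndL}{IndL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Grad}{Grad}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\begin{abstract}
The automorphic side of the Dolbeault geometric Langlands conjecture of P\u adurariu--Toda is the limit category of the stack of $G$-Higgs bundles. The conjecture is meant to respect parabolic induction and Hecke operators. For general $G$, however, the former was defined on limit categories only along Harder--Narasimhan strata, and the latter only for minuscule coweights. We remove both restrictions, for every reductive group and every curve, over the whole Hitchin base.

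We show that the constant term preserves limit categories, that it has a left adjoint in every degree, and that it satisfies second adjointness. The proof uses a theory of hyperbolic restriction for coherent sheaves on quasi-smooth stacks, together with wall crossing at Iwahori level.

We also construct Hecke operators for all dominant coweights, prove that they obey the fusion rules of the dual group, and relate them to the constant term.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Overview}
Let $C$ be a smooth projective curve of genus $g$ over an algebraically closed field $k$ of characteristic zero. Let $G$ be a connected reductive group with Langlands dual $^LG$. Refining a proposal of Donagi--Pantev~\cite{DP}, P\u adurariu--Toda~\cite{PT} conjectured an equivalence
\begin{align}\label{eq:DGLC}
\IndCoh(\Hig_{^LG}(w)^{\mathrm{ss}})_{-\chi}\simeq \IndL(\Hig_G(\chi))_w.
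\end{align}
The right-hand side is their \emph{limit category}, a classical limit of the category of D-modules on $\Bun_G$. It is cut out by bounds on weights along maps $B\Gm\to\Hig_G$.

What makes such an equivalence a Langlands correspondence is its compatibility with parabolic induction and with Hecke operators. On the left-hand side both operations are elementary. On the right-hand side they have been available only in part. Induction is obstructed by the failure of $\Hig_P\to\Hig_G$ to be proper~\cite[Subsection~1.3]{PT}. Hecke operators are obstructed by the singularities of Schubert varieties~\cite[Subsection~9.5]{PT}. In this paper we construct both operations in general. There are four main results.

\vspace{2mm}
{\bf (i) Eisenstein series.} For every parabolic subgroup and every degree, there is a parabolic induction functor between limit categories. It is left adjoint to an explicit constant term functor (Theorem~\ref{thm:eis}).

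\vspace{2mm}
{\bf (ii) Second adjointness.} Duality exchanges the constant terms along opposite parabolics (Theorem~\ref{thm:ct}).

\vspace{2mm}
{\bf (iii) Hecke operators.} Every dominant coweight gives an endofunctor of the limit category, and these multiply like the representations of $^LG$ (Theorems~\ref{thm:hecke} and~\ref{thm:heckect}).

\vspace{2mm}
{\bf (iv) Hyperbolic restriction.} On any quasi-smooth stack, the top weight part of the hyperbolic restriction of a coherent complex is coherent, and it has the formal properties known for constructible sheaves (Section~\ref{sec:hyp}).

\vspace{2mm}
We do not prove the equivalence~\eqref{eq:DGLC} itself. Our results supply the functors with which it is supposed to be compatible.

\subsection{Eisenstein series and constant terms}\label{subsec:introeis}
For a smooth stack $X$ with cotangent stack $\Omega_X$ and $\delta\in\mathrm{Pic}(X)_{\mathbb R}$, we write
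\[
\IL(X):=\IndL(\Omega_X)_{\delta\otimes\omega_X^{1/2}}.
\]
Inside it, $\LL(X)$ denotes the compact objects, and $\tL(X)$ denotes the objects that are coherent on every quasi-compact open substack. There is a duality $\bD$ on $\tL$ which inverts $\delta$.

Fix a rational character $w$ of $G$ and a point $c\in C$. Applying $w$ to the fiber at $c$ gives a class $\delta$ on $\Bun_G$, and on $\Bun_M$ for each Levi subgroup $M$. After a choice of $\omega_C^{1/2}$, the category $\IL(\Bun_G)$ is a direct sum of categories as in the right-hand side of~\eqref{eq:DGLC}, and each of those occurs for some $w$~\cite[Subsections~7.2, 7.3]{PT}.

Let $P\subset G$ be a parabolic subgroup with Levi quotient $M$, and let $\fn$ be the Lie algebra of its unipotent radical. Consider the diagram
\[
\Hig_M\stackrel{q}{\longleftarrow}\Hig_P\stackrel{p}{\longrightarrow}\Hig_G.
\]
For a perfect complex $K$, put $\Det K=\det K[\rank K]$. We define
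\begin{align}\label{eq:CTP}
\CT_P(E):=\bigl(q_*p^!E\otimes\Det(\Gamma(C,\fn)[1])\bigr)_w.
\end{align}
Here $\fn$ is twisted by the universal $M$-bundle, and $(-)_w$ is the summand on which the connected center of $M$ acts through $w$.

\begin{thm}\emph{(Theorem~\ref{thm:ct}, Theorem~\ref{thm:eis})}\label{intro:eis}
For every $C$, $G$, $P$ and $w$, the following hold.
\begin{enumerate}
\item The functor $\CT_P$ sends $\IL(\Bun_G)$ to $\IL(\Bun_M)$ and $\tL(\Bun_G)$ to $\tL(\Bun_M)$. It is transitive in $P$.
\item It has a left adjoint, which restricts to a functor
\[
\Eis_P\colon\LL(\Bun_M)\to\LL(\Bun_G).
\]
\item Let $P^-$ be the opposite parabolic. For $A\in\LL(\Bun_M)$ and $\bD E\in\tL(\Bun_G)$, we have
\[
\Hom(\CT_{P^-}E,\bD A)\cong\Hom(E,\bD\Eis_PA).
\]
\end{enumerate}
\end{thm}

The main point is (2). No condition is placed on the degree or on the stability of the $M$-Higgs bundles. Along a Harder--Narasimhan stratum, $\Eis_P$ is the functor that appears in the semiorthogonal decomposition of~\cite[Theorem~1.2]{PT}; see Remark~\ref{rmk:HN}.

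\subsection{Hecke operators}
Fix a point $x\neq c$ of $C$. For a dominant coweight $\mu$, let $V_\mu$ be the irreducible representation of $^LG$ and $d_\mu$ the dimension of the Schubert variety $\Gr^{\leq\mu}$.

\begin{thm}\emph{(Theorem~\ref{thm:hecke}, Theorem~\ref{thm:heckect})}\label{intro:hecke}
Let $k=\mathbb C$. For each dominant coweight $\mu$ there is an endofunctor $H_\mu$ of $\LL(\Bun_G)$, equal to that of~\cite{PT} if $\mu$ is minuscule. For $E\in\LL(\Bun_G)$ we have
\[
H_{\mu_2}H_{\mu_1}(E)\cong\bigoplus_\mu\Hom_{^LG}(V_\mu,V_{\mu_1}\otimes V_{\mu_2})\otimes H_\mu(E).
\]
The functor $\CT_P$ intertwines these operators with restriction of representations to $^LM$. This holds in $K$-theory for all $\mu$, and up to a filtration for minuscule $\mu$.
\end{thm}

\subsection{Outline of the proof}
For D-modules, the functor $\Eis_!$ is constructed from Drinfeld's compactification of $\Bun_P$~\cite{BG,DG16}. No such compactification is available for $\Hig_P$, so we argue differently.

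The inequality that defines the limit category says exactly that the weights of $p^!E$ are at most the weight selected in~\eqref{eq:CTP}. So $\CT_P$ extracts a top weight, and in top weight local cohomology agrees with $!$-restriction. This gives a Mackey formula for projective morphisms. For a $\mathbb P^1$-bundle, it is an exact triangle that relates the constant terms at the two fixed points.

We then add an Iwahori level structure at $x$ and walk through the affine apartment in a direction central in $M$. Each wall gives a $\mathbb P^1$-bundle, and the triangle shows that the existence of a left adjoint is unchanged when the wall is crossed. At the end of the walk the degree is very dominant. There $\Hig_P$ is a $\Theta$-stratum, and the adjoint can be written down.

\subsection{Relation to earlier work}
Limit categories, their smooth pull-backs and projective push-forwards, and extension across Harder--Narasimhan strata are due to P\u adurariu--Toda~\cite{PT}. Toda proved the nilpotent singular support version of~\eqref{eq:DGLC} in type $A$ over open subsets of the Hitchin base~\cite{T1,T2}. In~\cite{T1} he lists parabolic induction among the ingredients needed beyond reduced spectral curves.

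Recently Toda~\cite{T3} extended the semiorthogonal decompositions to $\Theta$-stratifications of symmetric stacks, and the functoriality to correspondences whose outgoing map is projective. Our Proposition~\ref{prop:ext} and the inequality in Proposition~\ref{prop:push} are statements of this kind, and we claim no novelty for them. We prove them in the form we need. The map $p$ above is not projective, so these results do not give Theorem~\ref{intro:eis}. Pull-push Eisenstein functors on ind-coherent sheaves, without weight conditions, are studied by Hanson~\cite{Han}.

Our results are modeled on Braden's theorem~\cite{Br} and on the work of Drinfeld--Gaitsgory~\cite{DG15,DG16}, from which we also take the reduction theory. We use Halpern-Leistner's theory of weights on attractors~\cite{HL} throughout. For linear quotient stacks, extracting an extreme weight is the coproduct of~\cite{PT2} and~\cite[Section~6]{PT}. Moving Eisenstein series by translations at Iwahori level is a familiar device for constructible sheaves; see for example~\cite{NY}. The idea of taking associated graded Hodge modules as Hecke kernels appears in~\cite{BFM,DP}. What we add is that the resulting functors act on limit categories.

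\subsection{Future directions}
We prove the fusion rules of Theorem~\ref{intro:hecke} on objects, and we do not construct a coherent monoidal action of $\mathrm{Rep}(^LG)$. For non-minuscule $\mu$, the compatibility with $\CT_P$ should also come from a filtration. Finally, we do not discuss nilpotent singular supports.

\section{Preliminaries}
In this section, we fix notation and restate the definition of limit categories as a single inequality.

\subsection{Conventions on stacks}
Stacks are derived, algebraic, locally of finite presentation over $k$, and have affine diagonal. Functors and fiber products are derived. A morphism $f$ is \emph{quasi-smooth} if $\bL_f$ is perfect of amplitude $[-1,1]$, and then $f^!=f^*\otimes\Det\bL_f$. A morphism is \emph{projective} if it is representable and proper, and its classical truncation has a relatively ample line bundle. We use ind-coherent sheaves as in~\cite{DG13}, and we identify the bounded below parts of $\IndCoh$ and $\QCoh$.

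For a complex $K$ with a $\Gm$-action, $K_a$ is its part of weight $a$, and $K^{>0}$ is the sum of its parts of positive weight. If $K$ is finite-dimensional, we put $c_1(K)=\sum_a a\,\chi(K_a)$. We let $\wmax(K)$ be the largest weight of $K$, with $\wmax(0)=-\infty$.

\subsection{Attracting and fixed loci}
Let $\Theta=\mathbb A^1/\Gm$, $\Grad(\fX)=\mathrm{Map}(B\Gm,\fX)$ and $\Filt(\fX)=\mathrm{Map}(\Theta,\fX)$. A \emph{graded point} of $\fX$ is a $k$-point of $\Grad(\fX)$. The \emph{attractor} of an open substack $\fZ\subset\Grad(\fX)$ is its preimage $\fS\subset\Filt(\fX)$. It comes with maps
\[
\fZ\stackrel{q}{\longleftarrow}\fS\stackrel{p}{\longrightarrow}\fX,\qquad s\colon\fZ\to\fS,\qquad qs=\mathrm{id}.
\]
If $\fZ$ is also closed and $p$ is a closed immersion, then $\fS$ is a \emph{$\Theta$-stratum} with \emph{center} $\fZ$. Complexes on $\fZ$ are graded by the tautological cocharacter, which we call $\lambda$. We use the following facts from~\cite[Section~1]{HL}.

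\begin{itemize}
\item[(F1)] We have $\bL_\fZ=(\bL_\fX|_\fZ)_0$ and $s^*\bL_\fS=(\bL_\fX|_\fZ)^{\leq0}$. Every point of $\fS$ specializes to a point of $s(\fZ)$. Hence $\Grad$ and $\Filt$ preserve smooth and quasi-smooth morphisms.
\item[(F2)] Each $N\in\QCoh(\fS)$ has a canonical decreasing weight filtration, with graded pieces $q^*((s^*N)_a)$. It is compatible with pull-back between attractors. We say that $N$ has weights $\leq m$ if the step of weights $>m$ vanishes. In that case $\Hom(q^*A,N)=\Hom(A,(s^*N)_m)$ for all $A$ of weight $m$.
\item[(F3)] Let $\Gm$ act on $U=\Spec A$, with attractor $U^+$ and fixed locus $U^0$. The algebra $\cO(U^+)$ has weights $\leq0$, and its part of weight $0$ is $\cO(U^0)$. It is obtained from $A$ by adjoining variables of negative degree and positive weight. A complex on $U^+/\Gm$ has weights $\leq m$ if and only if its global sections do.
\end{itemize}

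\begin{lemma}\label{lem:chart}
Let $\fX$ be quasi-smooth, $T$ a torus, and $\tau\colon BT\to\fX$ a map with underlying point $z$. There is a smooth map $\phi\colon U/T\to\fX$ and a fixed point $y\in U$ that induces $\tau$, with the following properties. The scheme $U$ is the derived zero locus of an equivariant map $Y\to V$, where $Y$ is smooth and affine, $T_yY=H^0(\bT_\fX|_z)$ and $V=H^1(\bT_\fX|_z)$. The non-zero weights of $\bT_\phi|_y$ are weights of $\fg_z=H^{-1}(\bT_\fX|_z)$.
\end{lemma}
\begin{proof}
Let $T'$ be the image of $T$ in $\mathrm{Aut}(z)$. By~\cite[Theorem~1.1]{AHR} there is a smooth map from a stack $\Spec R/T'$ to $\fX^{\mathrm{cl}}$ under which the residual gerbe of $z$ pulls back to $BT'$. This map extends to a smooth map to $\fX$, because the obstructions lie in the higher cohomology of $\Spec R/T'$. We replace $T'$ by $T$. Since $T$ is linearly reductive, the minimal presentation of a quasi-smooth scheme as a zero locus can be chosen equivariantly on an invariant affine neighborhood of $y$. Finally, $\bT_\phi|_y$ is the cone of $\mathrm{Lie}(T)\to\fg_z$.
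\end{proof}

We call $\phi$ a \emph{chart}. By (F1), the stacks $U^0/\Gm$ and $U^+/\Gm$ from the charts with $T=\Gm$ form smooth covers of $\Grad(\fX)$ and $\Filt(\fX)$.

\subsection{Heights and limit categories}
Let $\fX$ be quasi-smooth and $\nu$ a graded point. A \emph{regularization} of $\nu$ is a quasi-smooth map $\nu_V\colon V[-1]/\Gm\to\fX$ that extends $\nu$, where $V[-1]=\Spec\Sym(V^\vee[1])$. Regularizations correspond to equivariant surjections $V\to H^1(\nu^*\bT_\fX)$; see~\cite[Subsection~3.2]{PT} and~\cite[Section~4.1]{BPT}.

\begin{defn}
The \emph{height} of $E\in\Coh(\fX)$ at $\nu$ is
\[
h(E,\nu):=\wmax\,\Gamma(V[-1],\nu_V^*E)-c_1\bigl((\nu^*\bL_\fX\oplus V^\vee)^{>0}\bigr).
\]
\end{defn}

Adding a summand $V'$ to $V$ tensors the first complex with the exterior algebra of $V'^\vee$. So the height does not depend on the regularization. If $f$ is quasi-smooth, then $f\circ\nu_V$ is a regularization of $f\nu$. Therefore
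\begin{align}\label{eq:hpull}
\begin{split}
h(f^*E,\nu)&=h(E,f\nu)-c_1(\nu^*\bL_f^{>0}),\\
h(f^!E,\nu)&=h(E,f\nu)+c_1(\nu^*\bL_f^{<0}).
\end{split}
\end{align}
If $i\colon\fX\to\mathcal Y$ is a closed immersion into a smooth stack, then the fiber of $i$ over $i\nu$ is a regularization. Therefore
\begin{align}\label{eq:hemb}
h(E,\nu)=\wmax(\nu^*i^*i_*E)-c_1(\nu^*i^*\bL_{\mathcal Y}^{>0}).
\end{align}
Applying these formulas in charts shows that $h(E,-)$ is upper semicontinuous on $\Grad(\fX)$.

Let $\fM$ be quasi-compact and quasi-smooth with $\bL_\fM\simeq\bT_\fM$, and write $\delta(\nu)=c_1(\nu^*\delta)$. The limit category $\mathrm L(\fM)_\delta$ of~\cite[Subsection~3.2]{PT} consists of the objects $E\in\Coh(\fM)$ with
\begin{align}\label{eq:limit}
h(E,\nu)\leq\delta(\nu)-\tfrac12c_1(\nu^*\bL_\fM^{>0})\quad\text{for all }\nu.
\end{align}
Indeed, for the minimal regularization this is the upper bound imposed there. The lower bound at $\nu$ is the upper bound at $\nu^{-1}$. For a smooth quasi-compact stack $X$, the condition that defines $\LL(X)\subset\Coh(\Omega_X)$ becomes
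\begin{align}\label{eq:limitX}
h(E,\nu)\leq m_X(\nu):=\delta(\nu)-c_1(\nu^*\bT_X^{>0}).
\end{align}
In general $\IL(X)$ is the limit of the categories $\mathrm{Ind}(\LL(V))$ over the quasi-compact open substacks $V\subset X$.

\subsection{Functors for cotangent stacks}\label{subsec:funct}
A morphism $f\colon X'\to X$ of smooth stacks gives maps
\[
\Omega_{X'}\stackrel{\beta}{\longleftarrow}f^*\Omega_X\stackrel{\alpha}{\longrightarrow}\Omega_X,\qquad \bL_\alpha=\bL_f,\quad\bL_\beta=\bT_f[1].
\]
Put $f^{\Omega!}=\beta_*\alpha^!$, and put $f^\Omega_*=\alpha_*\beta^*$ if $f$ is schematic. Pull-back along the diagonal defines a product $\ot$. Its unit $\one$ is the push-forward of $\Det\bL_X$ along the zero section. These functors are compatible with composition, and they satisfy base change and the projection formula~\cite[Subsection~5.1]{PT}.

By~\cite[Theorem~1.14]{PT}, $f^{\Omega!}$ preserves $\tL$ and $\IL$ if $f$ is smooth, and $f_*^\Omega$ does so if $f$ is projective. Suppose that $f$ is smooth and projective of relative dimension $d$. Then Grothendieck duality for $\alpha$ and $\beta$ gives adjunctions
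\begin{align}\label{eq:adj}
f^{\Omega!}[-2d]\dashv f_*^\Omega\dashv f^{\Omega!}.
\end{align}
The duality of the introduction is $\bD(E)=\mathcal Hom(E,\cO_{\Omega_X})\otimes\Det\bL_X$.

\section{Hyperbolic restriction of coherent sheaves}\label{sec:hyp}
In this section, all stacks are quasi-smooth, and no symmetry of the cotangent complex is assumed. We study the top weight part of $q_*p^!E$.

\subsection{The affine case}
Let $\Gm$ act on $U=\Spec A$, and let $i\colon U\to Y$ be an equivariant closed immersion into a smooth affine scheme. Let $N=(T_Y|_{Y^0})^{<0}$ be the normal bundle of $Y^+$ along $Y^0$. Write $\Gamma_+$ for local cohomology along $U^+$. We call an $A$-algebra \emph{positive} if it is almost perfect as a module and is obtained by adjoining variables of negative degree and positive weight. Positivity is stable under base change, and $\cO(U^+)$ is positive by (F3).

\begin{lemma}\label{lem:local}
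Let $E\in\Coh(U/\Gm)$ and $F=i_*E$. Suppose that $h(E,y)\leq m$ for all $y\in U^0(k)$.
\begin{enumerate}
\item The complex $\Gamma_+E$ has weights $\leq m$. For every positive algebra $B$, the map $\Gamma_+\Hom_A(B,E)\to\Gamma_+E$ is an isomorphism in weights $\geq m$.
\item The complex $\Hom_A(\cO(U^+),E)$ has weights $\leq m$, and as complexes on $Y^0$ we have
\[
\Hom_A(\cO(U^+),E)_m\cong(F|_{Y^0}\otimes\det N)_m[-\rank N].
\]
\end{enumerate}
Conversely, if $\Hom_A(\cO(U^+),E)$ has weights $\leq m$, then $h(E,y)\leq m$ for all $y$.
\end{lemma}
\begin{proof}
By~\eqref{eq:hemb}, $h(E,y)$ is the largest weight of the fiber of $F|_{Y^0}\otimes\det N$ at $y$. The complex $\Gamma_+E$ is the local cohomology of $F$ along $Y^+$. Filter it by the order of poles, and filter each graded piece by (F2). The associated graded is
\[
\Gamma\bigl(Y^0,\ F|_{Y^0}\otimes\det N\otimes\Sym N\otimes\cO(Y^+)\bigr)[-\rank N].
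\]
The last two factors have weights $\leq0$, and their parts of weight $0$ are $\cO_{Y^0}$. So $\Gamma_+E$ has weights $\leq m$. The step of lowest pole order is $\Hom_Y(\cO(Y^+),F)$, and its part of weight $m$ is the right-hand side of (2).

Since $B$ is almost perfect and $E$ is bounded, $\Gamma_+\Hom_A(B,E)=\Hom_A(B,\Gamma_+E)$. The cone of $A\to B$ is a colimit of free modules with generators of positive weight. So the maps from this cone to $\Gamma_+E$ have weights $<m$. This proves (1).

The algebras $\cO(U^+)$ and $A\otimes_{\cO(Y)}\cO(Y^+)$ are positive and supported on $U^+$. By (1), the $\cO(Y^+)$-linear map
\[
\Hom_A(\cO(U^+),E)\to\Hom_Y(\cO(Y^+),F)
\]
is an isomorphism in weights $\geq m$. This proves (2). For the converse, apply (2) with $m$ equal to the maximal height; the right-hand side is then non-zero.
\end{proof}

\subsection{Definition and basic properties}
Let $\fZ\subset\Grad(\fX)$ be open, and let $m$ be a locally constant real function on $\fZ$.

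\begin{defn}
An object $E\in\Coh(\fX)$ has \emph{height $\leq m$} if $h(E,-)\leq m$ on $\fZ$. Its \emph{hyperbolic restriction} is then
\[
\Hyp(E):=(s^*p^!E)_m\in\QCoh(\fZ).
\]
It is zero on the components where $m$ is not an integer.
\end{defn}

A graded point $\nu$ of $\fZ$ gives a map $B\Gm^2\to\fX$, with cocharacters $\lambda$ and $\nu$. So $n\lambda+\nu$ is a graded point of $\fX$ for each integer $n$.

\begin{thm}\label{thm:hyp}
An object $E\in\Coh(\fX)$ has height $\leq m$ if and only if $p^!E$ has weights $\leq m$. In this case the following hold.
\begin{enumerate}
\item Let $f\colon\fX'\to\fX$ be quasi-smooth, and let $\fZ'\subset\Grad(\fX')$ be an open substack that maps to $\fZ$, by a map $f_0$. Then, with $m'=m+c_1(\bL_f^{<0})$ on $\fZ'$, we have
\[
\Hyp(f^!E)\cong f_0^!\Hyp(E)\otimes\Det(\bL_f^{<0}).
\]
Equivalently, $\Hyp(f^*E)\cong f_0^*\Hyp(E)\otimes\Det(\bL_f^{>0})^{-1}$.
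\item The complex $\Hyp(E)$ is coherent, and $\Hyp(E)\cong(q_*p^!E)_m$.
\item For each graded point $\nu$ of $\fZ$ and $n\gg0$, we have
\[
h(\Hyp(E),\nu)\leq h(E,n\lambda+\nu)-nm.
\]
\end{enumerate}
\end{thm}
\begin{proof}
The map $f_+\colon\fS'\to\fS$ induced by $f$ is quasi-smooth. So
\[
p'^!f^!E\cong f_+^*p^!E\otimes\Det\bL_{f_+}.
\]
By (F1), the last factor restricts to $\Det\bL_{f_0}\otimes\Det(\bL_f^{<0})$ on $\fZ'$. This proves (1). Applied to charts, the same formula and~\eqref{eq:hpull} reduce the first assertion to Lemma~\ref{lem:local}.

If an $\cO(U^+)$-module $K$ has weights $\leq m$, then the bar resolution gives
\begin{align}\label{eq:top}
\bigl(K\otimes_{\cO(U^+)}\cO(U^0)\bigr)_m=K_m.
\end{align}
So on a chart, $\Hyp(E)$ is the complex in Lemma~\ref{lem:local}~(2), which is coherent. The isomorphism in (2) follows from (F2).

For (3), we first take $\fX=U/T$ with $T=\Gm^2$. The isomorphism of Lemma~\ref{lem:local}~(2) is $T$-equivariant. Put $K=(F\otimes\det N)|_y$, and let $K_m$ be its part of $\lambda$-weight $m$. If $K_m=0$, the left-hand side of (3) is $-\infty$. Otherwise, \eqref{eq:hemb} shows that for $n\gg0$ both sides equal
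\[
\wmax_\nu(K_m)-c_1(\nu^*\bL_{Y^0}^{>0}).
\]
In general we take a chart $\phi$ at the map $B\Gm^2\to\fX$. For $n\gg0$, the weights of $\bL_\phi$ that are negative on $n\lambda+\nu$ are of two kinds: those negative on $\lambda$, and those zero on $\lambda$ and negative on $\nu$. By~\eqref{eq:hpull} and (1), passing from $E$ to $\phi^!E$ changes both sides of (3) by the same amount.
\end{proof}

\subsection{Projective push-forward}
Let $f\colon\fX'\to\fX$ be projective and let $\fZ$ be quasi-compact. The preimage of $\fZ$ in $\Grad(\fX')$ is a finite disjoint union $\coprod_a\fZ_a$, where $a$ is the weight of a fixed relatively ample line bundle. Let $\fS_a$ be the attractors, and let $f_a\colon\fZ_a\to\fZ$ and $f_{a+}\colon\fS_a\to\fS$ be the induced maps.

\begin{prop}\label{prop:push}
Suppose that $E\in\Coh(\fX')$ has height $\leq m$ on each $\fZ_a$. Then $f_*E$ has height $\leq m$, and $\Hyp(f_*E)$ has a functorial finite filtration with graded pieces $f_{a*}(\Hyp(E)|_{\fZ_a})$.
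\end{prop}
\begin{proof}
Put $Q=\fS\times_\fX\fX'$, with projections $r\colon Q\to\fS$ and $p_Q\colon Q\to\fX'$. By base change, $p^!f_*E=r_*p_Q^!E$.

Over a chart $U/\Gm$, the stack $\fX'$ becomes $U'/\Gm$, and the classical truncation of $U'$ is an invariant closed subscheme of $\mathbb P^n\times U$. The $\fS_a$ become the intersections of $U'\times_UU^+$ with the Bia\l ynicki-Birula strata of $\mathbb P^n$. Hence the $\fS_a$ stratify $Q$. More precisely, $Q$ has a finite chain of open substacks $Q_a$ such that $\fS_a$ is closed in $Q_a$ and its complement is the preceding one.

It follows that $p^!f_*E$ has a finite filtration whose graded pieces $P_a$ are the push-forwards of the local cohomology of $p_Q^!E|_{Q_a}$ along $\fS_a$. There are natural maps
\begin{align}\label{eq:maps}
s^*P_a\longleftarrow s^*f_{a+*}p_a^!E\longrightarrow f_{a*}s_a^*p_a^!E.
\end{align}
We claim that $P_a$ has weights $\leq m$ and that both maps are isomorphisms in weight $m$. By Theorem~\ref{thm:hyp}, this proves the proposition.

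The claim can be checked on a chart. The stratum $\fS_a$ is covered by the loci in $U'$ where one homogeneous coordinate of the corresponding weight does not vanish. Let $W$ be a finite intersection of such loci. It is invariant and affine, and $W^+=W\cap\fS_a$. The algebra $B=\cO(W)\otimes_{\cO(U)}\cO(U^+)$ is positive. The objects $P_a$ and $f_{a+*}p_a^!E$ are finite \v Cech complexes with terms
\[
\Gamma_+\Hom(B,E|_W)\quad\text{and}\quad\Hom(\cO(W^+),E|_W).
\]
By Lemma~\ref{lem:local}, these terms have weights $\leq m$ and agree in weight $m$. By~\eqref{eq:top}, the weight $m$ part of each object in~\eqref{eq:maps} is therefore the \v Cech complex with terms $\Hom(\cO(W^+),E|_W)_m$.
\end{proof}

\subsection{Duality}
Let $D=\mathcal Hom(-,\Det\bL)$ be Serre duality. Inverting $\lambda$ gives a second open immersion $\fZ\subset\Grad(\fX)$. We write $\Hyp^-$ for its hyperbolic restriction. The following is an analogue of Braden's theorem.

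\begin{prop}\label{prop:dual}
Suppose that $\fX=U/H$, where $H$ is reductive and $U$ has an equivariant closed immersion $i$ into a smooth quasi-projective scheme $Y$. Then $h(DE,\nu^{-1})=h(E,\nu)$. If $E$ has height $\leq m$, then $\Hyp^-(DE)\cong D\Hyp(E)$, functorially in $E$.
\end{prop}
\begin{proof}
The first claim follows from~\eqref{eq:hemb}, since $i_*$ commutes with $D$.

For the second, we may assume that $\fZ$ is open in $U^\lambda/H^\lambda$ for a cocharacter $\lambda$ of $H$. The smooth map $\phi\colon U/H^\lambda\to U/H$ induces the identity on $\fZ$, and $\phi^!D=D\phi^*$. By Theorem~\ref{thm:hyp}~(1), replacing $E$ by $\phi^*E$ twists both sides by $\Det(\bL_\phi^{>0})$. So we may assume that $\lambda$ is central.

The attractor $U^+$ and the repeller $U^-$ of a component $U^0$ of the fixed locus are locally closed in $U$. By (F1), their derived intersection is $U^0$. Evaluation gives an $H$-equivariant pairing
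\[
\mathcal Hom(\cO_{U^+},E)\otimes\mathcal Hom(\cO_{U^-},DE)\to\mathcal Hom(\cO_{U^0},\Det\bL_\fX)=\Det\bL_\fZ,
\]
and hence a map $\Hyp^-(DE)\to D\Hyp(E)$. We check that it is an isomorphism on $\lambda$-invariant affine open subsets, after push-forward to $Y^0$. The pairing is compatible with the same pairing for $F=i_*E$ on $Y$. By Lemma~\ref{lem:local}~(2), it becomes the evaluation pairing between a weight space of $F|_{Y^0}$ and the opposite weight space of $F^\vee|_{Y^0}$, twisted by shifted line bundles. This pairing is perfect.
\end{proof}

\section{Constant term functors}
In this section, we apply hyperbolic restriction to limit categories.

\subsection{The case of cotangent stacks}
Let $X$ be a smooth stack and $Z\subset\Grad(X)$ an open substack. The preimage of $Z$ in $\Grad(\Omega_X)$ is $\Omega_Z$. Let $p$ and $q$ be the maps from the attractor of $\Omega_Z$. We define a continuous functor on $\IndCoh(\Omega_X)$ by
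\[
\CT_Z(E):=\bigl(q_*p^!E\otimes\Det(\bT_X^{>0})\bigr)_{\delta(\lambda)}.
\]
If $Z$ is quasi-compact, this functor factors through restriction to a quasi-compact open substack of $X$.

\begin{prop}\label{prop:ct}
The functor $\CT_Z$ sends $\tL(X)$ to $\tL(Z)$ and $\IL(X)$ to $\IL(Z)$. If $Z$ is quasi-compact, it has the following properties on these categories.
\begin{enumerate}
\item Let $f\colon X'\to X$ be smooth, and let $Z'\subset\Grad(X')$ be a quasi-compact open substack that maps to $Z$, by a map $f_0$. Then
\[
\CT_{Z'}f^{\Omega!}\cong f_0^{\Omega!}\CT_Z[2\rank\bT_f^{>0}].
\]
\item Let $f\colon X'\to X$ be projective, and let $\coprod Z_a$ be the preimage of $Z$. Then $\CT_Zf^\Omega_*$ has a finite filtration with graded pieces $f_{a*}^\Omega\CT_{Z_a}$.
\item If $X$ is the quotient of a quasi-projective scheme by a reductive group, then $\CT_Z^-\bD\cong\bD\CT_Z$ on $\LL(X)$.
\end{enumerate}
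\end{prop}
\begin{proof}
By continuity, it is enough to treat $E\in\LL(X)$ with $X$ quasi-compact. By~\eqref{eq:limitX}, $E$ has height $\leq m_X$. Theorem~\ref{thm:hyp}~(2) shows that
\[
\CT_Z(E)\cong\Hyp(E)\otimes\Det(\bT_X^{>0})
\]
is coherent. For a graded point $\nu$ of $\Omega_Z$ and $n\gg0$, we have
\[
m_X(n\lambda+\nu)-n\,m_X(\lambda)=m_Z(\nu)-c_1\bigl(\nu^*(\bT_X^{\lambda>0})\bigr).
\]
So Theorem~\ref{thm:hyp}~(3) gives $h(\CT_ZE,\nu)\leq m_Z(\nu)$, which is the first assertion.

Applying $\Grad$ to the correspondence $(\beta,\alpha)$ of $f$ gives the correspondence of $f_0$, respectively of the $f_a$. In (1), the map $\alpha$ is smooth and $\beta$ is a closed immersion. By~\eqref{eq:hpull}, $\alpha^!E$ has height $\leq m_{X'}$. Theorem~\ref{thm:hyp}~(1) and Proposition~\ref{prop:push} give the isomorphism in (1), up to the twist
\[
\Det(\bL_f^{<0})\otimes\Det(\bT_f^{>0})=\cO[2\rank\bT_f^{>0}].
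\]
In (2), the map $\beta$ is quasi-smooth and $\alpha$ is projective. By~\eqref{eq:hpull}, $\beta^*E$ has height $\leq m_X$, so the same two results apply. No twist remains, since
\[
\Det(\bL_\beta^{>0})^{-1}\otimes\Det(\bT_X^{>0})=\Det(\bT_{X'}^{>0}).
\]
For (3), we have $\bD=D\otimes\Det(\bT_X)^{-1}$. The claim follows from Proposition~\ref{prop:dual} and the decomposition $\bT_X|_Z=\bT_X^{<0}\oplus\bT_Z\oplus\bT_X^{>0}$.
\end{proof}

\subsection{The case of Higgs bundles}
Fix $T\subset B\subset P$ and a dominant cocharacter $\lambda$ with $P=G^{\lambda\geq0}$ and $M=G^\lambda$. Then $\Bun_M$ is open and closed in $\Grad(\Bun_G)$, with attractor $\Bun_P$. The attractor of $\Hig_M$ is $\Hig_P$, and $\bT_{\Bun_G}^{>0}=\Gamma(C,\fn)[1]$.

\begin{thm}\label{thm:ct}
On $\IL(\Bun_G)$ we have $\CT_P=\CT_{\Bun_M}$. In particular, $\CT_P$ preserves $\tL$ and $\IL$. Moreover:
\begin{enumerate}
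\item For a parabolic $P'\subset P$ we have $\CT_{P'}\cong\CT_{P'\cap M}\CT_P$.
\item For $E\in\tL(\Bun_G)$ we have $\CT_{P^-}\bD E\cong\bD\CT_PE$ over each quasi-compact open substack of $\Bun_M$.
\end{enumerate}
\end{thm}
\begin{proof}
A central cocharacter of $M$ acts trivially on $\bT_{\Bun_M}$. By~\eqref{eq:limitX}, the connected center of $M$ acts through $w$ on every object of $\IL(\Bun_M)$. So the summand of $\lambda$-weight $\delta(\lambda)$ is the summand in~\eqref{eq:CTP}.

Part (1) is base change for $\Hig_{P'}=\Hig_P\times_{\Hig_M}\Hig_{P'\cap M}$, together with the multiplicativity of $\Det$. Part (2) follows from Proposition~\ref{prop:ct}~(3). Indeed, each quasi-compact open substack of $\Bun_G$ is the quotient of a smooth quasi-projective scheme by some $\GL_n$~\cite[Subsection~10.5]{PT}.
\end{proof}

\begin{remark}
By Lemma~\ref{lem:local}~(2), we have $\CT_PE=0$ if and only if~\eqref{eq:limitX} is strict on $\Hig_M$. So an object of $\tL(\Bun_G)$ is cuspidal exactly when its weights avoid the boundary of the window at all non-central graded points.
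\end{remark}

\section{Eisenstein series}
In this section, we construct the left adjoint of $\CT_P$. We call a continuous functor between presentable dg-categories \emph{good} if it has a left adjoint. Equivalently, it commutes with products. Good functors are closed under composition, shifts, cones and direct summands.

\subsection{\texorpdfstring{Contractive $\Theta$-strata}{Contractive Theta-strata}}
We need the following proposition for strata whose centers have no good moduli space. Its proof is given in Subsection~\ref{subsec:ext}.

\begin{prop}\label{prop:ext}
Let $\fM$ be quasi-compact and quasi-smooth with $\bL_\fM\simeq\bT_\fM$. Let $j\colon\fM^\circ\to\fM$ be the complement of a $\Theta$-stratum. Then $j^*\colon\mathrm L(\fM)_\delta\to\mathrm L(\fM^\circ)_\delta$ has a fully faithful left adjoint $j_!$.
\end{prop}

Let $X$ be smooth and quasi-compact. We say that a $\Theta$-stratum $S\subset X$ with center $Z$ is \emph{contractive} if $H^0(\bT_X|_z)^{>0}=0$ for all $z\in Z$.

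\begin{lemma}\label{lem:contr}
If $S$ is contractive, then the restriction $\IL(X)\to\IL(X\setminus S)$ has a fully faithful left adjoint, and $\CT_Z$ is good.
\end{lemma}
\begin{proof}
The attractor $\fS$ of $\Omega_Z$ is the total space of the step of weights $\geq0$ in $\bL_X|_S$. The quotient of $\bL_X|_S$ by this step restricts to $\bL_X^{<0}$ on $Z$. By assumption it is a vector bundle placed in degree $1$ along $Z$, and hence on all of $S$. So $\fS\to\Omega_X|_S$ is an isomorphism on classical truncations. Thus $\fS$ is a $\Theta$-stratum with complement $\Omega_{X\setminus S}$, and Proposition~\ref{prop:ext} gives the first claim.

For $A\in\LL(Z)$, put $A'=q^*(A\otimes\Det(\bT_X^{>0})^{-1})$. The object $A$ has weight $\delta(\lambda)$, so $\Hom(p_*A',E)=\Hom(A,\CT_ZE)$. It remains to show that $p_*A'\in\LL(X)$. Write $\bT_X|_Z=\bT^+\oplus\bT_Z\oplus\bT^-$ according to the sign of $\lambda$. Then $\bL_q$ has class $(\bT^+)^\vee+\bT^-$. For a graded point $\nu$ of $\fS$, formula~\eqref{eq:hpull} gives
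\[
h(A',\nu)\leq m_Z(q\nu)-c_1\bigl(\nu^*q^*(\bT^+\oplus\bT^-)^{>0}\bigr)=m_X(p\nu).
\]
By Proposition~\ref{prop:push}, the object $p_*A'$ satisfies~\eqref{eq:limitX}.
\end{proof}

\subsection{\texorpdfstring{Truncations of $\Bun_G$}{Truncations of Bun G}}
Let $\alpha_i$ be the simple roots. For rational coweights, write $\gamma'\leq_G\gamma$ if $\gamma-\gamma'$ is a non-negative combination of the simple coroots of $G$. We call $\gamma$ \emph{deep} if $\langle\alpha_i,\gamma\rangle>2g$ for all $i$. Let $\Bun_G^{\leq\gamma}$ be the quasi-compact open substack of bundles of Harder--Narasimhan type $\leq_G\gamma$.

We use the following fact from~\cite[Sections~7--10]{DG15}. For deep $\gamma$ and any standard parabolic $P$, the map
\begin{align}\label{eq:red}
\Bun_P\times_{\Bun_M}\Bun_M^{\leq\gamma}\to\Bun_G^{\leq\gamma}
\end{align}
is a closed immersion. Its image consists of the bundles of type $\leq_M\gamma$. So it is a $\Theta$-stratum with center $\Bun_M^{\leq\gamma}$.

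Let $\Bun_G^I\to\Bun_G$ be the $G/B$-bundle of $B$-reductions at $x$. The preimage of~\eqref{eq:red} in $\Bun_G^I$ is a union of attractors, indexed by the $P$-orbits in $G/B$. Order them by increasing dimension of the orbit. Then each one is a $\Theta$-stratum in the complement of the preceding ones.

\begin{lemma}\label{lem:deep}
The stratum~\eqref{eq:red} and the strata above it in $\Bun_G^I$ are contractive.
\end{lemma}
\begin{proof}
Let $F$ be an $M$-bundle of type $\gamma'\leq_M\gamma$. For $\alpha_i$ outside $M$ we have $\langle\alpha_i,\gamma'\rangle\geq\langle\alpha_i,\gamma\rangle>2g$. The Harder--Narasimhan slopes of $\fn_F$ are the values on $\gamma'$ of the roots of $\fn$, so they exceed $2g$. Hence $H^1(C,\fn_F(-x))=0$. For both stacks, $H^0(\bT)^{>0}$ is a quotient of this space.
\end{proof}

\begin{prop}\label{prop:trunc}
Let $X$ be $\Bun_G$ or $\Bun_G^I$, and let $\gamma$ be deep. Then the restriction $\IL(X)\to\IL(X^{\leq\gamma})$ has a fully faithful left adjoint $j_!$.
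\end{prop}
\begin{proof}
Let $\rho$ be half the sum of the positive coroots. The coweights $\gamma+t\rho$ with $t\geq0$ are deep. The truncations $X^{\leq\gamma+t\rho}$ exhaust an open and closed substack of $X$, and they change only at a discrete set of values of $t$.

At such a value, we pass from $t$ to $t-\varepsilon$ by lowering the coefficients of the simple coroots one at a time. For small $\varepsilon$, each step removes the locus~\eqref{eq:red} for a maximal parabolic and a deep coweight. By Lemmas~\ref{lem:contr} and~\ref{lem:deep}, all restriction functors in the exhaustion have fully faithful left adjoints. This property passes to the limit by~\cite[Proposition~2.2]{PT}.
\end{proof}

By the same reference, the objects $j_!A$ with $A\in\LL(X^{\leq\gamma})$ are compact generators of $\IL(X)$. Moreover $j_!A$ restricts, on each larger deep truncation, to the corresponding extension of $A$.

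\subsection{Parahoric level structures}
Let $t$ be a coordinate at $x$ and $K=k(\!(t)\!)$. For a facet $F$ of the apartment of $T$, let $G_F\subset G(K)$ be the parahoric subgroup. Let $\Bun_F$ be the smooth stack of torsors under the group scheme on $C$ that is $G$ away from $x$ and $G_F$ at $x$~\cite{Hei}. For the fundamental alcove $A_0$ we have $\Bun_{A_0}=\Bun_G^I$. An element $n\in G(K)$ that normalizes $T$ gives an isomorphism $\Bun_F\cong\Bun_{nF}$, by regluing at $x$. Since $c\neq x$, the class $\delta$ is compatible with all maps below.

Let $I_M\subset M(K)$ be the standard Iwahori subgroup, and suppose that $G_F\cap M(K)=I_M$. Then the centralizer of $\lambda$ in the above group scheme is the Iwahori group scheme of $M$. Conjugacy classes of cocharacters of a smooth affine group scheme are open. So we obtain an open immersion
\[
\sigma_F\colon\Bun_M^I\to\Grad(\Bun_F).
\]
Let $\tau$ be the automorphism of $\Bun_M^I$ that twists a bundle by $\lambda(\cO_C(x))$. It adds $\lambda$ to the Harder--Narasimhan type.

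\begin{lemma}\label{lem:gallery}
For each $N>0$ there are alcoves $A_0,\ldots,A_r$, with $A_{l-1}$ and $A_l$ adjacent along a facet $F_l$, such that:
\begin{enumerate}
\item the groups $G_{A_l}$ and $G_{F_l}$ all meet $M(K)$ in $I_M$;
\item the map $\pi_l\colon\Bun_{A_l}\to\Bun_{F_l}$ is a $\mathbb P^1$-bundle, and the preimage of $\sigma_{F_l}$ in $\Grad(\Bun_{A_l})$ consists of two copies of $\Bun_M^I$. One is $\sigma_{A_l}$. The other is $\sigma_{A_{l-1}}$, under an isomorphism $\Bun_{A_l}\cong\Bun_{A_{l-1}}$;
\item there is an isomorphism $\Bun_{A_r}\cong\Bun_G^I$ that takes $\sigma_{A_r}$ to $\sigma_{A_0}\tau^N$.
\end{enumerate}
\end{lemma}
\begin{proof}
The automorphism $\tau^N$ is regluing by one of the central elements $t^{\pm N\lambda}$ of $M(K)$. Let $A_r$ be the translate of $A_0$ for which regluing by this element maps $\Bun_{A_r}$ to $\Bun_{A_0}$. This gives (3).

Join a general point of $A_0$ to its translate in $A_r$ by a segment. The segment crosses the walls one at a time, which defines the $A_l$ and $F_l$. It is parallel to $\lambda$, so the affine roots of $M$ are constant on it. This gives (1), and it shows that the root of the wall $F_l$ does not vanish on $\lambda$.

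Hence $\lambda$ acts non-trivially on the fiber $G_{F_l}/G_{A_l}\cong\mathbb P^1$ of $\pi_l$. The fixed points are the cosets of $1$ and $n$, where $n\in G_{F_l}$ lifts the reflection in the wall. Their stabilizers are $G_{A_l}$ and $G_{A_{l-1}}$, and both contain $I_M$. This gives (2), where the isomorphism is regluing by $n$.
\end{proof}

\subsection{Existence of Eisenstein series}
\begin{thm}\label{thm:eis}
The functor $\CT_P\colon\IL(\Bun_G)\to\IL(\Bun_M)$ has a left adjoint $\Eis_P$, and $\Eis_P$ preserves compact objects.
\end{thm}
\begin{proof}
The second claim follows from the first, since $\CT_P$ is continuous. We prove the first claim in three steps.

\setcounter{step}{0}
\begin{step}
Reduction to Iwahori level.
\end{step}
It is enough to define the adjoint on a set of generators. By Proposition~\ref{prop:trunc} for $M$, it is enough to show that $\CT_U$ is good when $U=\Bun_M^{\leq\gamma}$ and $\gamma$ is deep for $M$. Let $\pi_M\colon U^I\to U$ and $\pi\colon\Bun_G^I\to\Bun_G$ be the projections.

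Choose $N$ such that $\gamma+N\lambda$ is deep for $G$, and take alcoves as in Lemma~\ref{lem:gallery}. Write
\[
\CT_l\colon\IL(\Bun_{A_l})\to\IL(U^I),\qquad\CT'_l\colon\IL(\Bun_{F_l})\to\IL(U^I)
\]
for the constant terms along $\sigma_{A_l}(U^I)$ and $\sigma_{F_l}(U^I)$. By Proposition~\ref{prop:ct}~(1), the functors $\pi_M^{\Omega!}\CT_U$ and $\CT_0\pi^{\Omega!}$ agree up to shift. By Lemma~\ref{lem:summand} below, $\CT_U$ is then a direct summand of a shift of $\pi^\Omega_{M*}\CT_0\pi^{\Omega!}$. The outer two functors are good by~\eqref{eq:adj}. So it is enough to show that $\CT_0$ is good.

\begin{step}
The functor $\CT_r$ is good.
\end{step}
By Lemma~\ref{lem:gallery}~(3), $\CT_r$ is identified with the constant term of $X=\Bun_G^I$ along $Z=\sigma_{A_0}(\tau^NU^I)$. We have $\tau^NU=\Bun_M^{\leq\gamma+N\lambda}$. The attractor of $Z$ lies above the stratum~\eqref{eq:red} for $\gamma+N\lambda$, and it corresponds to the closed orbit $P/B\subset G/B$. So it is a contractive $\Theta$-stratum of $X^{\leq\gamma+N\lambda}$. Thus $\CT_r$ is the composition
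\[
\IL(X)\to\IL(X^{\leq\gamma+N\lambda})\to\IL(Z).
\]
The first functor is good by Proposition~\ref{prop:trunc}, and the second by Lemma~\ref{lem:contr}.

\begin{step}
If $\CT_l$ is good, then so is $\CT_{l-1}$.
\end{step}
The map $\pi_l$ sends $\sigma_{A_l}(U^I)$ isomorphically to $\sigma_{F_l}(U^I)$. By Proposition~\ref{prop:ct}~(1), $\CT'_l$ is a shift of $\CT_l\pi_l^{\Omega!}$, so it is good. By~\eqref{eq:adj}, the functor $\CT'_l\pi_{l*}^\Omega$ is also good. By Proposition~\ref{prop:ct}~(2) and Lemma~\ref{lem:gallery}~(2), this functor has a filtration with two graded pieces, $\CT_l$ and $\CT_{l-1}$. Therefore $\CT_{l-1}$ is good. Descending induction on $l$ completes the proof.
\end{proof}

The proof relied on the following lemma.

\begin{lemma}\label{lem:summand}
The identity functor is a direct summand of $\pi^\Omega_{M*}\pi_M^{\Omega!}$.
\end{lemma}
\begin{proof}
By the projection formula, this functor is $\pi^\Omega_{M*}(\one)\ot(-)$. The map $\pi_M$ is a base change of $f\colon BB_M\to BM$, where $B_M=B\cap M$. So it is enough to show that $\one$ is a summand of $f_*^\Omega\one$.

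Let $d=\dim M/B_M$. The Koszul resolution gives a filtration of $f_*^\Omega\one$ with graded pieces
\[
\one\otimes\Gamma(M/B_M,\Omega^{d-i})[d+i]=\one\otimes H^{d-i,d-i}(M/B_M)[2i],\qquad 0\leq i\leq d.
\]
The group $M$ acts trivially on these Hodge groups. The algebra $\mathrm{Ext}^*(\one,\one)=\Sym(\mathfrak m^\vee[-2])^M$ vanishes in odd degrees, so the filtration splits. The piece with $i=0$ is $\one$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{intro:eis}]
Only (3) remains. The compact object $A$ is of the form $j_!$ for a quasi-compact open substack. So Theorem~\ref{thm:ct}~(2) gives
\[
\Hom(\Eis_PA,\bD E)\cong\Hom(A,\CT_P\bD E)\cong\Hom(A,\bD\CT_{P^-}E).
\]
Now apply $\bD$ to the outer terms.
\end{proof}

\begin{remark}\label{rmk:HN}
Let $A$ be an object of a quasi-BPS category on $\Hig_M(\chi_M)^{\mathrm{ss}}$, and suppose that the slope of $\chi_M$ is a Harder--Narasimhan type for $P$. Then $\Eis_P(j_!A)$ and $j_!p_*A'$, with $A'$ as in the proof of Lemma~\ref{lem:contr}, corepresent the same functor. So $\Eis_P$ extends the embeddings in~\cite[Theorem~1.2]{PT}, up to the normalizing line bundle.
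\end{remark}

\section{Hecke operators on limit categories}
In this section, $k=\mathbb C$ and $X=\Bun_G$. We attach functors to Hodge modules on singular correspondences, and apply this to Hecke stacks.

\subsection{Functors given by Hodge modules}
A pure Hodge module $K$ on a smooth stack $\cA$ is a compatible system of polarizable Hodge modules on smooth charts. Its Hodge filtration gives a coherent sheaf $\gr K$ on $\Omega_\cA$~\cite[Subsection~4.3]{PT}. For the constant Hodge module, this sheaf is $\one[-\dim\cA]$. We use two facts.
\begin{itemize}
\item[(H1)] If $f$ is quasi-projective, and projective on the support of $K$, then $\cH^i(f^\Omega_*\gr K)\cong\gr\cH^i(f_*K)$.
\item[(H2)] If $f$ is non-characteristic for $K$, then $f^{\Omega!}\gr K\cong\gr f^!K$.
\end{itemize}
For schemes, these follow from Laumon's formulas~\cite{Lau} and from Saito's theorems on strictness and non-characteristic restriction~\cite{Sai}. They are canonical isomorphisms of shifted sheaves, compatible with smooth pull-back. So they descend to stacks.

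Let $V\subset X$ be a quasi-compact open substack. Consider a stack $\cH$ with a map $q\colon\cH\to X$ and a flat projective map $p\colon\cH\to V$. An \emph{envelope} of $\cH$ is a closed immersion $\cH\to\cA$ over $X\times V$, where $\cA$ is smooth over $X\times V$ and quasi-projective over $V$. We keep the names $q$ and $p$ for the projections of $\cA$. For a Hodge module $K$ on $\cH$, that is, one on $\cA$ with support in $\cH$, we put
\[
\Phi_K(E):=p_*^\Omega\bigl(q^{\Omega!}E\ot\gr K\bigr)[\dim X]\in\IndCoh(\Omega_V).
\]

\begin{lemma}\label{lem:env}
Envelopes exist, and $\Phi_K$ does not depend on the envelope. If $f\colon\cH'\to\cH$ is a map over $X\times V$ and $K'$ is a Hodge module on $\cH'$, then $\Phi_{K'}$ has a finite filtration with graded pieces $\Phi_{\cH^i(f_*K')}[-i]$.
\end{lemma}
\begin{proof}
The image of $q$ lies in an open substack $Y/\GL_n$ with $Y$ smooth and quasi-projective. So $q$ is given by a vector bundle $\mathcal W$ on $\cH$ and a section of the associated $Y$-bundle. Embed $\cH$ in a projective bundle over $V$. For $a\gg0$, the sheaf $p_*\mathcal W(a)$ is a vector bundle and generates $\mathcal W(a)$. This gives a closed immersion of $\cH$ into the fiber product $\mathcal P$ of the projective bundle with a Grassmann bundle, and $\mathcal W$ extends to $\mathcal P$. The associated $Y$-bundle over $\mathcal P$ is an envelope.

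Let $\cA$ and $\cA'$ be envelopes of $\cH$ and $\cH'$. Then $\cA''=\cA'\times_{X\times V}\cA$ is an envelope of $\cH'$. Let $r$ be either projection of $\cA''$. By the projection formula, the functor defined by $\gr K'$ on $\cA''$ equals the functor defined by $r^\Omega_*\gr K'$ on the target of $r$. By (H1), this kernel is $\gr K'$ on $\cA'$. On $\cA$, its cohomology sheaves are $\gr\cH^i(f_*K')$. This gives the filtration, and the case $f=\mathrm{id}$ gives the independence.
\end{proof}

If $\cH$ is smooth and $K$ is constant, the projection formula gives
\begin{align}\label{eq:smoothK}
\Phi_K\cong p_*^\Omega q^{\Omega!}[-\dim p],
\end{align}
where $p$ and $q$ are now the projections of $\cH$ itself.

\subsection{Construction of Hecke operators}
Let $\cH_\mu$ be the stack of modifications at $x$ of type $\leq\mu$, with projections $q,p\colon\cH_\mu\to X$. Both are projective and locally trivial in the smooth topology, and the fiber of $q$ is $\Gr^{\leq\mu}$. Over each $V$ we put
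\[
H_\mu:=\Phi_{\IC(\cH_\mu)}.
\]
By Lemma~\ref{lem:env}, these functors are compatible with shrinking $V$. So they glue along an increasing sequence of open substacks that exhausts $X$. For minuscule $\mu$, formula~\eqref{eq:smoothK} shows that $H_\mu$ is the functor of~\cite[Subsection~9.5]{PT}.

\begin{thm}\label{thm:hecke}
The functor $H_\mu$ preserves $\tL(X)$ and $\LL(X)$. For $E\in\LL(X)$ we have
\begin{align}\label{eq:fusion}
H_{\mu_2}H_{\mu_1}(E)\cong\bigoplus_\mu\Hom_{^LG}(V_\mu,V_{\mu_1}\otimes V_{\mu_2})\otimes H_\mu(E).
\end{align}
\end{thm}
\begin{proof}
Choose a projective $G(k[\![t]\!])$-equivariant resolution $R\to\Gr^{\leq\mu}$. It gives a resolution $f\colon\widetilde\cH\to\cH_\mu$ that is pulled back from the local Hecke stack. So both projections $\tilde q,\tilde p$ of $\widetilde\cH$ are smooth and projective. The functor
\[
\Psi_R:=\tilde p^\Omega_*\tilde q^{\Omega!}
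\]
preserves $\tL(X)$ and $\IL(X)$. By~\eqref{eq:adj} it has a continuous right adjoint, so it also preserves $\LL(X)$.

By the decomposition theorem and equivariance, each $\cH^i(f_*\IC(\widetilde\cH))$ is a sum of the modules $\IC(\cH_{\mu'})$ with $\mu'\leq\mu$, tensored with constant Hodge structures. The module $\IC(\cH_\mu)$ occurs exactly once in total. By Lemma~\ref{lem:env}, over each $V$ the functor $\Psi_R$ is an iterated extension of one shift of $H_\mu$ and of shifts of $H_{\mu'}$ with $\mu'<\mu$. By induction on $\mu$, the functor $H_\mu$ preserves $\tL(X)$.

Let $V$ range over finite disjoint unions of deep truncations. An object $E'\in\tL(X)$ is compact if and only if, for some $V$, the map $j_!(E'|_V)\to E'$ is an isomorphism. For fixed $V$, this can be checked on each larger $V'$, and it is stable under cones there. So the same induction shows that $H_\mu$ preserves $\LL(X)$.

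For~\eqref{eq:fusion}, take an envelope $\cA_2$ of $\cH_{\mu_2}$ over $V$. Take an envelope $\cA_1$ of $\cH_{\mu_1}$ over an open substack $V_1$ that contains $q(\cA_2)$. Then $\cA_1\times_{V_1}\cA_2$ is an envelope of the convolution stack $\cH'=\cH_{\mu_1}\times_X\cH_{\mu_2}$. By base change and the projection formula, the kernel of $H_{\mu_2}H_{\mu_1}$ on this envelope is the pull-back of
\[
\gr\bigl(\IC(\cH_{\mu_1})\boxtimes\IC(\cH_{\mu_2})\bigr)[\dim X]
\]
from $\cA_1\times\cA_2$. This pull-back is non-characteristic, because $\cH_{\mu_1}\to V_1$ is locally trivial. By (H2) the kernel is $\gr\IC(\cH')$.

By the geometric Satake equivalence~\cite{Lus,MV}, the push-forward of $\IC(\cH')$ to $\cH_{\mu_1+\mu_2}$ is concentrated in degree zero. It is the sum of the $\IC(\cH_\mu)$, with the multiplicities in~\eqref{eq:fusion}. Lemma~\ref{lem:env} now gives~\eqref{eq:fusion} over $V$. Both sides are compact, so for large $V$ both are $j_!$ of their restrictions to $V$.
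\end{proof}

\subsection{Interaction of Hecke operators with constant terms}
We write $H^M_{\mu'}$, $V^M_{\mu'}$ and $d^M_{\mu'}$ for the same objects for $M$. Let $b_{\mu\mu'}$ be the multiplicity of $V^M_{\mu'}$ in $V_\mu$.

\begin{thm}\label{thm:heckect}
Let $E\in\tL(X)$, and let $U\subset\Bun_M$ be quasi-compact and open. In the Grothendieck group of $\LL(U)$ we have
\[
[\CT_PH_\mu E]=\sum_{\mu'}(-1)^{d_\mu-d^M_{\mu'}}\,b_{\mu\mu'}\,[H^M_{\mu'}\CT_PE].
\]
If $\mu$ is minuscule, then $\CT_PH_\mu E$ has a functorial filtration over $U$. Its graded pieces are shifts of $H^M_{\mu'}\CT_PE$, one for each constituent $V^M_{\mu'}$ of $V_\mu$.
\end{thm}
\begin{proof}
The preimages of $\Bun_M$ in $\Grad(\widetilde\cH)$ under $\tilde p$ and $\tilde q$ coincide. They form the correspondence for $M$ attached to the fixed locus $R^\lambda\to\Gr_M$. By Proposition~\ref{prop:ct}~(1) and (2), $\CT_P\Psi_RE$ has a filtration over $U$. Its graded pieces are even shifts of $\Psi_{R'}\CT_PE$, where $R'$ runs over the components of $R^\lambda$. If $\mu$ is minuscule, we take $R=\Gr^\mu$. The components are then the $\Gr_M^{\mu'}$, where $\mu'$ is an $M$-dominant Weyl conjugate of $\mu$. This proves the second claim.

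For the first claim, consider the character
\[
\sum_{\xi}\chi(R_{t^\xi})\,e^\xi=\sum_{\mu''}n_{\mu''}\,\mathrm{ch}\,V_{\mu''},
\]
where $\xi$ runs over the coweights and $R_{t^\xi}$ is the fiber of $R$ over $t^\xi$. By~\cite{Lus}, the stalk of $\IC(\Gr^{\leq\mu''})$ at $t^\xi$ has Euler characteristic $(-1)^{d_{\mu''}}\dim V_{\mu''}(\xi)$. So Lemma~\ref{lem:env} gives
\[
[\Psi_R]=\sum_{\mu''}(-1)^{d_{\mu''}}n_{\mu''}[H_{\mu''}].
\]
The same formula holds for $R^\lambda$ and $M$. It involves the same character, because a variety and its fixed locus have the same Euler characteristic. So the claimed identity holds for this linear combination of the $H_{\mu''}$. We have $n_\mu=1$, and $n_{\mu''}=0$ unless $\mu''\leq\mu$. The claim follows by induction on $\mu$.
\end{proof}

\section{Some complementary results}
In this section, we prove Proposition~\ref{prop:ext} and show that its hypothesis is needed.

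\subsection{Proof of Proposition~\ref{prop:ext}}\label{subsec:ext}
We use the following form of the window theorem.

\begin{thm}\emph{(\cite[Theorem~3.3.1 and Section~2]{HL})}\label{thm:window}
Let $\fM$ be quasi-compact and quasi-smooth, and let $p\colon\fS\to\fM$ be a $\Theta$-stratum with center $\fZ$ and complement $\fM^\circ$. Suppose that $H^{-1}(\bL_\fM|_z)$ has weights $\geq0$ for all $z\in\fZ$. Let $a\in\mathbb Z$.
\begin{enumerate}
\item Each object of $\Coh(\fM^\circ)$ extends to an object $E\in\Coh(\fM)$ such that $E|_\fZ$ has weights $\geq a$ and $p^!E$ has weights $<a$.
\item If $E|_\fZ$ has weights $\geq a$ and $p^!E'$ has weights $<a$, then $\Hom(E,E')=\Hom(j^*E,j^*E')$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Proposition~\ref{prop:ext}]
We may assume that $\fS$ is connected. Let $m(\nu)$ be the right-hand side of~\eqref{eq:limit}.

\setcounter{step}{0}
\begin{step}
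Choice of an extension.
\end{step}
Let $z\in\fZ$. Since $p$ is a closed immersion, (F1) shows that $\fg_z$ has weights $\geq0$. By self-duality $H^{-1}(\bL_\fM|_z)\cong\fg_z$, so Theorem~\ref{thm:window} applies. Put $a=\lfloor m(\lambda)\rfloor+1$, and let $E$ be the extension of an object of $\mathrm L(\fM^\circ)_\delta$ given by (1). By Theorem~\ref{thm:hyp}, every $E'\in\mathrm L(\fM)_\delta$ satisfies the hypothesis of (2). So it is enough to show that
\[
d(\nu):=h(E,\nu)-m(\nu)\leq0
\]
for every graded point $\nu$ with image in $\fS$.

By Theorem~\ref{thm:hyp} we have $d(\lambda)\leq0$. The minimal regularization has $V^\vee=\fg_z$. The complex $\Gamma(V[-1],\nu_V^*E)$ is then filtered by shifts of $E|_z\otimes\bigwedge^i\fg_z$, so its $\lambda$-weights are $\geq a$. With $n=c_1(\bL_\fM|_z^{>0})$, we get $h(E,-\lambda)\leq-a-n$ and $m(-\lambda)=-m(\lambda)-n$. Hence
\begin{align}\label{eq:ends}
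d(\lambda)\leq0,\qquad d(-\lambda)<0.
\end{align}

\begin{step}
Reduction to a torus of rank two.
\end{step}
A graded point of $\fS$ gives a map $\Theta\times B\Gm\to\fM$. So it specializes to a graded point $\nu$ that commutes with $\lambda$, at some $z\in\fZ$. By semicontinuity it is enough to treat this $\nu$.

Take a chart $\phi\colon U/T\to\fM$ for $T=\Gm^2$ as in Lemma~\ref{lem:chart}. Let $F$ be the push-forward of $\phi^*E$ to $Y$. We may assume that $F|_y\neq0$. For a cocharacter $\xi$ of $T$ and a point $y'\in U^\xi$, the value of $d$ at $(y',\xi)$ is $\wmax_\xi(F|_{y'})-b(y',\xi)$, where
\[
b(y',\xi)=\delta(\xi)+\tfrac12c_1(\bL_\fM|_{y'}^{\xi>0})+c_1((V^\vee)^{\xi>0})
\]
is locally constant in $y'$. Put $W=T_yY$, which is self-dual. At $y$, the complex $\bL_\fM$ has class $W-\fg_z-\fg_z^\vee$, and $V^\vee=\fg_z$. So at $y$ we have
\begin{align}\label{eq:d}
d(\xi)=\wmax_\xi(F|_y)-\tfrac12c_1(W^{\xi>0})-(\text{a linear function of }\xi).
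\end{align}

\begin{step}
A maximum principle.
\end{step}
Suppose that $d(\nu)>0$. The function $u\mapsto d(\nu+u\lambda)$ on $\mathbb R$ is piecewise linear, with rational break points. By~\eqref{eq:ends}, it tends to $-\infty$ as $u\to-\infty$, and it is non-increasing for $u\gg0$. Let $u_0$ be the smallest point where it attains its maximum. The slope decreases strictly at $u_0$. Let $\xi$ be a positive integral multiple of $\nu+u_0\lambda$. Then $d(\xi)>0$.

Let $F'$ be the summand of $F|_{Y^\xi}$ of $\xi$-weight $\wmax_\xi(F|_y)$. Let $\ell$ be the difference between the largest and the smallest $\lambda$-weight of $F'|_y$. Let $\eta$ be the sum of the positive $\lambda$-weights of $W^\xi$. By~\eqref{eq:d} and the self-duality of $W$, the slope changes by $\ell-\eta$ at $u_0$. We obtain a contradiction by showing that $\ell\geq\eta$.

Let $S\subset U^{\mathrm{cl}}$ be the preimage of $\fS$. We have $d\leq0$ outside $\fS$, while $d(\xi)>0$ at $y$. So near $y$, the complex $F'$ is supported on $S$. By (F1) and Lemma~\ref{lem:chart}, the cotangent space of $S$ at $y$ has $\lambda$-weights $\leq0$. Hence all functions of positive $\lambda$-weight vanish on $S$ near $y$.

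Choose $\lambda$-homogeneous local coordinates on $Y^\xi$ at $y$. Let $x_1,\ldots,x_e$ be those of positive weight; their weights add up to $\eta$. Tensor $F'$ with the Koszul complex of the remaining coordinates. Then $y$ is an isolated point of the support, and the summand $K$ at $y$ has finite-dimensional graded cohomology. The fiber $F'|_y$ is the tensor product of $K$ with the Koszul complex of $x_1,\ldots,x_e$, so $K\neq0$.

Let $a_1\leq a_2$ be the extreme weights of $K$. The weight $a_1$ occurs only in the first term of the Koszul filtration, and $a_2+\eta$ occurs only in the last. So both are weights of $F'|_y$, and $\ell\geq\eta$.
\end{proof}

\subsection{Co-truncative open substacks}
A footnote in~\cite[Subsection~1.9]{PT} suggests that $j_!$ exists for every open substack that is co-truncative in the sense of~\cite{DG15}. Proposition~\ref{prop:trunc} confirms this for the deep truncations of $\Bun_G$. It fails in general.

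Let $X=\mathbb P^1/\mathbb G_a$, and let $j$ be the inclusion of the open point. It is co-truncative, because $X$ has finitely many points. All stabilizers are unipotent, so $\LL(X)=\Coh(\Omega_X)$. Suppose that $j_!k$ exists. Its support is closed and contains the open point, so it meets the closed complement $i\colon Z\to\Omega_X$. Then $j_!k$ has a non-zero map to a shift of the push-forward of the top cohomology sheaf of $i^*j_!k$. This contradicts the adjunction.

\begin{thebibliography}{DG16}

\bibitem[AHR]{AHR} J.~Alper, J.~Hall, and D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. \textbf{191} (2020), 675--738.

\bibitem[BFM]{BFM} R.~Bezrukavnikov, M.~Finkelberg, and I.~Mirkovi\'c, \emph{Equivariant homology and K-theory of affine Grassmannians and Toda lattices}, Compos. Math. \textbf{141} (2005), 746--768.

\bibitem[BG]{BG} A.~Braverman and D.~Gaitsgory, \emph{Geometric Eisenstein series}, Invent. Math. \textbf{150} (2002), 287--384.

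\bibitem[BPT]{BPT} C.~Bu, T.~P\u adurariu, and Y.~Toda, \emph{Semiorthogonal decompositions for stacks}, arXiv:2605.25976.

\bibitem[Br]{Br} T.~Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups \textbf{8} (2003), 209--216.

\bibitem[DG13]{DG13} V.~Drinfeld and D.~Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. \textbf{23} (2013), 149--294.

\bibitem[DG15]{DG15} V.~Drinfeld and D.~Gaitsgory, \emph{Compact generation of the category of D-modules on the stack of $G$-bundles on a curve}, Camb. J. Math. \textbf{3} (2015), 19--125.

\bibitem[DG16]{DG16} V.~Drinfeld and D.~Gaitsgory, \emph{Geometric constant term functor(s)}, Selecta Math. \textbf{22} (2016), 1881--1951.

\bibitem[DP]{DP} R.~Donagi and T.~Pantev, \emph{Langlands duality for Hitchin systems}, Invent. Math. \textbf{189} (2012), 653--735.

\bibitem[Han]{Han} R.~Hanson, \emph{Geometric Eisenstein series in non-abelian Hodge theory and hyperholomorphic branes from supersymmetry}, arXiv:2512.24239.

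\bibitem[Hei]{Hei} J.~Heinloth, \emph{Uniformization of $\mathcal G$-bundles}, Math. Ann. \textbf{347} (2010), 499--528.

\bibitem[HL]{HL} D.~Halpern-Leistner, \emph{Derived $\Theta$-stratifications and the $D$-equivalence conjecture}, arXiv:2010.01127.

\bibitem[Lau]{Lau} G.~Laumon, \emph{Sur la cat\'egorie d\'eriv\'ee des $\mathcal D$-modules filtr\'es}, Lecture Notes in Math., vol.~1016, Springer, 1983, 151--237.

\bibitem[Lus]{Lus} G.~Lusztig, \emph{Singularities, character formulas, and a $q$-analog of weight multiplicities}, Ast\'erisque \textbf{101--102} (1983), 208--229.

\bibitem[MV]{MV} I.~Mirkovi\'c and K.~Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. \textbf{166} (2007), 95--143.

\bibitem[NY]{NY} D.~Nadler and Z.~Yun, \emph{Geometric Langlands correspondence for $\mathrm{SL}(2)$, $\mathrm{PGL}(2)$ over the pair of pants}, Compos. Math. \textbf{155} (2019), 324--371.

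\bibitem[PT]{PT} T.~P\u adurariu and Y.~Toda, \emph{The Dolbeault geometric Langlands conjecture via limit categories}, arXiv preprint, August 2025.

\bibitem[PT2]{PT2} T.~P\u adurariu and Y.~Toda, \emph{Categorical and K-theoretic Donaldson--Thomas theory of $\mathbb C^3$ (part II)}, Forum Math. Sigma \textbf{11} (2023), e108.

\bibitem[Sai]{Sai} M.~Saito, \emph{Modules de Hodge polarisables}, Publ. Res. Inst. Math. Sci. \textbf{24} (1988), 849--995.

\bibitem[T1]{T1} Y.~Toda, \emph{A proof of Dolbeault geometric Langlands for $\GL_2$ with reduced spectral curves}, arXiv:2602.09359.

\bibitem[T2]{T2} Y.~Toda, \emph{The Dolbeault geometric Langlands correspondence for type A groups beyond the elliptic locus}, arXiv:2606.28878.

\bibitem[T3]{T3} Y.~Toda, \emph{Semiorthogonal decompositions of limit categories for symmetric stacks}, arXiv:2611.33771.

\end{thebibliography}

\end{document}
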